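# Meromorphic functions with arbitrarily many completely invariant domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that a meromorphic function has at most two completely invariant Fatou components. For every $N$, finite or infinite, we construct a transcendental meromorphic function whose Fatou set consists of exactly $N$ completely invariant attracting basins.

## 1. Introduction

A Fatou component $D$ of a meromorphic function $f:\mathbb C\to\widehat{\mathbb C}$ is *completely invariant* if $f^{-1}(D)=D$. The function $\tan z$ has two such components. The conjecture that there are never more than two goes back to Baker, Kotus and Lü [BKL, p. 608]. It is Question 13 of Bergweiler's survey [Be], and is restated in [BE] and [Er, §6].

The best previous results known to us are these.

- The conjecture holds for rational maps (Fatou, Brolin) and for functions with finitely many singular values [BKL, Theorem 4.5]. In the latter class, two such components fill the Fatou set [CW], and their common boundary is a Jordan curve [BE].
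- Rempe-Gillen and Sixsmith [RS] disproved a non-dynamical analogue. For $z+\tan z$ there are infinitely many disjoint simply connected domains with connected preimages. These domains are not Fatou components, so the conjecture remained open.
- Martí-Pete, Rempe and Waterman [MRW] showed that *wandering* Fatou components can form Lakes of Wada.

**Theorem.** *For every $N\in\{1,2,3,\dots\}\cup\{\infty\}$ there is a transcendental meromorphic function on $\mathbb C$ whose Fatou set has exactly $N$ components. Each component is the full basin of an attracting fixed point, and so is completely invariant.*

For $N\ge2$ the components are simply connected, and each has the Julia set $J$ as its boundary [BE, Lemma 1]. So for $N\ge3$ the whole of $J\cup\{\infty\}$ is a Lakes of Wada continuum. The theorem also shows that two completely invariant components need not fill the Fatou set [Be, Question 14]. Our functions have infinitely many poles, and we do not settle the corresponding problem for entire functions.

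**Method.** One ingredient of our construction echoes an idea of Chen and Keen [CK], who place a singular value on a pole. Its orbit ends at the essential singularity, so it sustains no attracting cycle. Pull-backs of different tracts meet at the prepoles, and an orbit that ends at $\infty$ can be steered by a small perturbation.

We argue by induction. At each stage the function is fixed only on a disc $K$, whose exterior plays the role of the essential singularity. Every singular value outside the immediate basins is kept "polar": its orbit leaves $K$. The graph on which we approximate passes from one basin to another only through such polar points. This prevents the critical values created by approximation from obstructing later steps.

Successive approximation follows [EL, MRW], and joining preimages by long thin arms is inspired by [RS]. Lemma 6 is in the spirit of [BL, BEL].

**Conventions.** Arcs, graphs and their deformations are semialgebraic. Such sets have finitely many components, can be triangulated, and are preserved by images and preimages under rational maps [BCR]. A *band* along an arc is an embedded rectangle with that arc as midline. A compact set is *full* if its complement is connected.

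We use two standard facts. A full connected compact plane polyhedron is contractible. A domain stays connected when we remove a full compact subset, a slit with one free end, or a crosscut joining two different complementary components.

## 2. Stages

Let $f$ be a nonconstant rational map, $K=\{|z|\le R\}$ and $E=\widehat{\mathbb C}\setminus K$. Let $\Delta_1,\dots,\Delta_N\subset\operatorname{int}K$ be disjoint closed round discs, called *traps*, with $f(\Delta_i)\subset\operatorname{int}\Delta_i$. We follow orbits only until they enter $E$.

- $M$ is the open set of points whose orbit meets $E$, including $E$ itself. The first point of the orbit in $E$ is its *exit point*.
- $B_i^n=\{z: z,\dots,f^n(z)\in K,\ f^n(z)\in\Delta_i\}$ and $B_i=\bigcup_nB_i^n$.
- $U_i^n$ is the component of $B_i^n$ containing $\Delta_i$, and $U_i=\bigcup_n U_i^n$.
- $C_i$ is the component of $\widehat{\mathbb C}\setminus M$ containing $\Delta_i$.

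The sets $U_i^n$ and $C_i$ are compact and forward invariant. Every compact subset of $B_i$ lies in some $B_i^n$, so $U_i$ is the path component of $\Delta_i$ in $B_i$.

We call $(f,K,\Delta_1,\dots,\Delta_N)$ a **stage** if the following hold.

**(S1)** $M$ is connected and the $C_i$ are distinct.

**(S2)** $\partial K$ contains no pole or critical point, $f(\partial K)\subset E\cup\bigcup U_i$, and $f$ maps $\partial K\cap f(\partial K)$ into $\bigcup\operatorname{int}\Delta_i$.

**(S3)** The critical values of $f|_K$ lie in $M\cup\bigcup U_i$.

**(S4)** For each $i$ there is a path from $\operatorname{int}\Delta_i$ to a point $t_i\in\partial K$ that lies in $\operatorname{int}U_i$ apart from $t_i$, and $f(t_i)\in\operatorname{int}\Delta_i$.

Fix a stage. Let $\Sigma$ be the set of points of $K$ that lie in $f(\partial K)$ or are critical values of $f|_K$. Each of its finitely many components is a point of $M$ or lies in some $U_i^n$.

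**Lemma 1.** *(a) If $x\in C_j$ and $f(x)\in\Delta_i$, then $j=i$ and $x\in U_i$.*

*(b) The set $M\cup\bigcup B_i$ is dense.*

*Proof.* (a) Invariance of $C_j$ gives $j=i$.

Every component of $B_i^n$ is full. Indeed, a bounded complementary component would miss the connected set $M$. Then $f^n$ would be holomorphic there, and would map it into $\Delta_i$ by the maximum principle.

Take $n$ so large that $T=U_i^n$ contains $\Sigma\cap C_i$. The continuum $C_i$ is full, so it lies in a closed polygonal Jordan region that misses $\Sigma\setminus C_i$. Intersect this region with $K$, and let $\Omega$ be the component containing $C_i$. Both $T$ and $\Omega$ are full, hence contractible, and $T$ is a retract of $\Omega$.

Let $\chi$ denote the Euler characteristic, counted by open cells. If $O$ is a component of $\Omega\setminus T$, then $T\cup O$ is also a retract of $\Omega$. Hence $\chi(O)=\chi(T\cup O)-\chi(T)=0$.

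Let $\widetilde\Omega$ be the component of $K\cap f^{-1}(\Omega)$ containing $C_i$, and put $\widetilde T=\widetilde\Omega\cap f^{-1}(T)$. Since $\Omega\setminus T$ misses $\Sigma$, the map $f:\widetilde\Omega\setminus\widetilde T\to\Omega\setminus T$ is a finite covering over each $O$. Therefore
$$\chi(\widetilde T)=\chi(\widetilde\Omega)\le1 .$$
The components of $\widetilde T$ are components of $B_i^{n+1}$, so each has Euler characteristic $1$. Thus $\widetilde T$ is connected. It contains $x$ and $\Delta_i$, so $x\in U_i$.

(b) Let $J_k$ be the set of $z$ with $z,\dots,f^k(z)\in K\setminus\bigcup\operatorname{int}\Delta_i$. We must show that $J_\infty=\bigcap J_k$ has no interior.

Let $S$ consist of the traps and the orbits of points of $\Sigma$ before they exit. These orbits exit or are trapped in bounded time, so $S$ is compact. The open set $G_0=\operatorname{int}K\setminus S$ contains $J_\infty$.

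Put $G_{k+1}=K\cap f^{-1}(G_k)$. Then $G_k\subset G_0\cap J_k$, and $f^k:G_k\to G_0$ is a covering on each component. For large $k$ we have $J_k\subset G_0$, so $G_k\Subset G_0$. Hence $f^k$ uniformly expands the hyperbolic metric of $G_0$ on $J_\infty$. The iterates are bounded on $J_\infty$, so it has no interior. ∎

## 3. Arcs that map back along themselves

Let $P\subset E$ be a finite set containing $\infty$ and the exit points of all critical points in $K\cap M$. Let $M^*$ be the set of points of $M$ whose exit point is not in $P$. The set $M\setminus M^*$ is closed and discrete in $M$, so $M^*$ is a domain. It contains no critical point of $f|_K$.

An *arc system* is a finite family of arcs $\gamma:[0,1]\to\widehat{\mathbb C}$ such that:

- their interiors are disjoint and lie in $M^*$, and their endpoints are not in $M^*$;
- $\gamma(t)\in E$ for small $t>0$;
- no endpoint in $K$ is a fixed point of $f$.

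Write $\Gamma$ for the union of the interiors, and $z'\prec z$ if $z'$ strictly precedes $z$ on the same arc. A point $z\in\Gamma$ *descends* if $f(z)\prec z$ or $f(z)\notin M$. The second alternative cannot occur for $z\in K$.

The system is *adapted* to a compact set $L\subset K$ if all points of $\Gamma$ in some neighbourhood of $L$ descend. A *modification* is an embedding $H:\Gamma\to M^*$ that is the identity near the endpoints. It gives a new arc system $H(\Gamma)$, with the transported order.

**Lemma 2 (stretching).** *Let $\Gamma$ be adapted to $L$. Let $\lambda:[-1,2]\to M^*\setminus L$ be an arc with $\lambda([-1,\eta])\subset\Gamma$ for small $\eta>0$. Let $W$ be a neighbourhood of $\lambda([0,2])$, and let $Z$ be a compact set with $f(Z\cap L)\cap(L\cup\lambda)=\emptyset$. Then there is a modification $H$ such that $H(\Gamma)$ is adapted to $L$ and:*

1. *$H$ fixes $\lambda(-1)$, and $H(\lambda([-1,\eta]))=\lambda([-1,1])$ for some small $\eta>0$;*
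2. *there is a compact set $W'$ disjoint from $Z$ such that, if $H(z)\ne z$, then $z$ and $H(z)$ both lie in $W$ or both lie in $W'$.*

*Proof.* Choose a compact semialgebraic neighbourhood $Q$ of $L$ so small that:

- it misses $\lambda$, $P$, the critical points outside $K$, and the fixed points on $\overline\Gamma$;
- all points of $\Gamma$ near $Q$ descend;
- $f(Z\cap Q)\cap(Q\cup\lambda)=\emptyset$.

Put $\Lambda_0=\lambda$ and $\Lambda_{k+1}=Q\cap f^{-1}(\Lambda_k)$. These sets lie in $M^*$, and they are pairwise disjoint because $\lambda\cap Q=\emptyset$. For $k\ge1$ they miss $Z$ and the critical points.

If $z\in\Gamma\cap\Lambda_k$, then $f^k(z)\prec\dots\prec f(z)\prec z$. By compactness, each step lowers the arc parameter by a definite amount. So $\Gamma\cap\Lambda_m=\emptyset$ for some $m$.

For $k\le m$, each component of $\Lambda_k$ is an arc or a point, parametrised as $\mu:[a_\mu,b_\mu]\to\Lambda_k$ with $f^k\circ\mu=\lambda$. Call $k$ its *level*. For $k\ge1$, call the component $\mu'$ containing $f(\mu)$ its *parent*. If $b_\mu<b_{\mu'}$, then $\mu(b_\mu)\in\partial Q$, so $\mu(b_\mu)\notin L$.

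We may assume that $\mu(a_\mu)\notin\Gamma$ whenever $a_\mu>0$. To arrange this, move $\Gamma$ off $\lambda(a_\mu)$ by a homeomorphism supported in a tiny disc. Apply its lifts at all points of $\Lambda_k\cap f^{-k}(\lambda(a_\mu))$ for $k\le m$. The resulting homeomorphism commutes with $f$ at points of $\Gamma$ near $Q$, so all the properties above persist.

Choose a band along $\lambda$ with coordinates $(s,r)\in[-1,2]\times[-\delta,\delta]$. Lift it to bands $[a_\mu,b_\mu]\times[-\delta,\delta]$ along all the $\mu$, so that $f$ preserves coordinates. For small $\delta$, compactness gives the following.

- The bands are disjoint and lie in $M^*$. The part $s\ge0$ of the band along $\lambda$ lies in $W$.
- Bands of positive level miss $Z$, and their points on $\Gamma$ descend.
- $\Gamma$ misses the bands of level $m$ and all sides $s=a_\mu>0$.
- A point near $L$ whose image lies in a band of level $k<m$ lies in a band of level $k+1$.

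Let $\phi$ be a piecewise linear homeomorphism of $[-1,2]$ that is the identity on $[-1,0]$, with $\phi(s)\ge s$ and $\phi(\eta)=1$. Put $\phi_r=(1-|r|/\delta)\phi+(|r|/\delta)\,\mathrm{id}$. For a small $\kappa>0$, define on the band along $\mu$
$$H(s,r)=\bigl(\min\{\phi_r(s),\ b_\mu-\kappa(b_\mu-s)\},\ r\bigr),$$
and let $H$ be the identity elsewhere.

This embeds each band in itself and fixes its boundary, except possibly a side $s=a_\mu>0$. As $\Gamma$ misses those sides, $H|_\Gamma$ is a modification. It satisfies 1 and 2.

It remains to check that points $H(z)$ near $L$ descend. If $z$ lies in no band, then neither $z$ nor $f(z)$ is moved. If $z$ lies in the band along $\mu$, then $f(H(z))=H(f(z))\prec H(z)$, unless $b_\mu<b_{\mu'}$ and the second term of the minimum is the smaller. In that case $H(z)$ is close to $\mu(b_\mu)\notin L$. For small $\delta$ and $\kappa$, such points stay away from $L$. ∎

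**Lemma 3.** *Let $V$ be a semialgebraic domain with $E\setminus P\subset V\subset M^*$. Let $D$ be an open round disc such that*
$$D\cap V\neq\emptyset,\qquad \overline D\subset M^*,\qquad f|_{\overline D}\text{ is injective},\qquad f(\overline D)\subset V\setminus\overline D. \tag{3.1}$$
*If $\Gamma$ is adapted to $L=K\setminus(V\cup D)$, then some modification of $\Gamma$ is adapted to $K\setminus V$.*

*Proof.* Put $A=\overline D\setminus V$, so that $K\setminus V=L\cup A$. The set $A$ is full. Call $z\in\Gamma\cap A$ *bad* if every neighbourhood of $z$ contains a point of $\Gamma$ that does not descend. The bad points form a compact subset of $D$, and we must remove them.

We apply Lemma 2 repeatedly with $Z=\overline D\cup f(\overline D)$. This is permitted for every $\lambda\subset V\cup D$ that misses $f(\partial D\setminus V)$.

Choose a disc $D'\Subset D$ that meets $V$ and contains the bad points. Finitely many components of $\Gamma\cap D$ meet $D'$. Stretch each in turn, with $W\Subset D'$, until it contains a point of $V$. At each turn, let $W$ avoid the points obtained for earlier components.

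Nothing changes near $f(\overline D)$ or $\overline D\setminus D'$, so the bad points remain in $D'$. Now every component of $\Gamma\cap D$ that contains a bad point meets $V$.

Let $c$ be one of the finitely many components of $\Gamma\cap D\cap A$ that contain a bad point, and let $\gamma$ be its arc. There are two cases.

*Case 1: $c$ is compact.* Extend $c$ slightly into $V$ at both ends, to a subarc $\sigma\subset D$ of $\gamma$. Then $f(A\cup\sigma)$ is a full compact subset of $V$, so it does not disconnect $V$.

Let $\lambda$ begin with a short subarc of $\gamma$ in $E\setminus P$, close to the initial endpoint of $\gamma$. Let it continue through $V\setminus f(A\cup\sigma)$, and finish along $f(\sigma)$. Parametrise it so that $f(c)\subset\lambda((0,1))$.

*Case 2: exactly one end of $c$ tends to $\partial D$.* Let $\sigma\subset D$ be a subarc of $\gamma$ that starts in $c$ near this end, before all the bad points of $c$. Let it run through the rest of $c$ and slightly into $V$. Put $\lambda=f(\sigma)$. An initial piece of $\lambda$ lies on $\gamma$, because the points near the start of $\sigma$ descend. Parametrise $\lambda$ as in Lemma 2, with $f(c\cap\sigma)\subset\lambda([-1,1))$.

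In both cases $\lambda\subset V$ and $\lambda\cap f(A)=f(c\cap\sigma)$. Apply Lemma 2 with $\overline W$ disjoint from $A$ and from the compact set $f(\Gamma\cap A)\setminus\lambda((-\tfrac12,1))$. Then $\Gamma$ is unchanged near $A$.

Afterwards $\lambda([-1,1])$ is a subarc of $\gamma$. It is disjoint from $c$, and $\lambda(-1)$ precedes a point of $c$, so the whole subarc precedes $c$. Hence no point of $\Gamma\cap A$ with image in $\lambda((-1,1))$ is bad. All other points of $\Gamma\cap A$ keep their status.

Thus $c$ has no bad points left, and none have been created. Repeat for the remaining components. ∎

**Proposition 4.** *If all points of $\Gamma$ near its endpoints in $K$ descend, then some modification of $\Gamma$ is adapted to $K$.*

*Proof.* Call a domain *admissible* if it is obtained from $E\setminus P$ by successively adding finitely many discs as in (3.1). The union of two admissible domains is admissible. Let $V_\infty$ be the union of all admissible domains. We claim that $V_\infty=M^*$.

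If not, choose $z\in M^*\cap\partial V_\infty$ with least exit time. Then $z\in K$. If $z\in\partial K$, then $f(z)\in E\setminus P$ by (S2). Otherwise the points of $V_\infty$ near $z$ map into $V_\infty$, so $f(z)\in V_\infty$ by minimality. In either case a small disc about $z$ satisfies (3.1) for some admissible domain. This contradiction proves the claim.

The hypothesis makes $\Gamma$ adapted to $K\setminus M^*$. By compactness it is adapted to $K\setminus V$ for some admissible $V$. Remove the discs of $V$ in reverse order, using Lemma 3. ∎

## 4. The inductive step

**Proposition 5.** *Let $(f,K,\Delta_1,\dots,\Delta_N)$ be a stage. Let $N'\in\{N,N+1\}$ and $\varepsilon>0$. Let $G\subset\mathbb C$ be open and nonempty, and let $x\in K$ satisfy $f(x)\in\operatorname{int}\Delta_k$. Then there is a stage $(g,K',\Delta_1,\dots,\Delta_{N'})$ of radius $R'\ge2R$ such that:*

1. *$g-f$ is holomorphic on $K$ with $|g-f|<\varepsilon$, and $g$ has a pole in $K'\setminus K$;*
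2. *along some path from $\Delta_k$ to $x$, all $g$-orbits stay in $\operatorname{int}K'$ and enter $\Delta_k$;*
3. *the $g$-orbit of some $y\in G$ stays in $\operatorname{int}K'$ and enters a trap.*

The proof occupies this section. We take $k=1$.

If $G$ meets some $B_i$, choose $y$ there. Otherwise $G$ meets $M$, by Lemma 1(b), and the points of $G\cap M$ with least exit time form an open set. Choose $y$ among them so that its exit point $y'$ is finite, is not on $f(\partial K)$, and is not the exit point of a critical point of $f|_K$.

Let $P$ consist of $\infty$, the exit points of the critical points in $K\cap M$, and $y'$ if it is defined.

### 4.1. Arms, a bridge, and drains

Choose polygonal *arms* from the points $t_i$ to $\infty$, with disjoint interiors in $E\setminus P$. Each leaves $\partial K$ transversally and ends with a radial ray. The $C_i$ are distinct, so the arms do not disconnect $M^*$.

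If $x\notin U_1$, we also need a *bridge*. Take a path from $f(x)$ to $t_1$ as in (S4). Lift it from $x$, stopping if it reaches $\partial K$. This gives a path $\ell\subset B_1$ from $x$ to a point $t'$. By Lemma 1(a), $\ell$ meets no $C_j$.

The bridge is an arc through $M^*$ from $t_1$ to $t'$ whose interior avoids the arms. It begins with a segment in $E$ transverse to $\partial K$, and it ends as follows.

- If $f(t')=t_1$, its final piece is a lift of its initial piece.
- Otherwise $t'\in\partial K$ and $f(t')\in\operatorname{int}U_1$, and its final piece is a radial segment in $E$.

The bridge joins different complementary components, so $M^*$ minus the arms and the bridge is still connected.

Fix a closed sector at $\infty$ that contains no final ray of an arm. We draw disjoint *drains*, each starting at $\infty$ along a radial ray inside this sector.

- For each side of each arm and of the bridge, one drain ends at the initial point of that arc. Its last segment lies in $E$, next to the arc on that side.
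- For each pole in $K$, one drain ends at that pole. Its final piece is a lift of its initial piece.

The drains can be drawn one at a time. After any number of them have been drawn, every component of the remaining part of $M^*$ still reaches $\infty$ inside the sector.

These arcs form an arc system whose points near the endpoints in $K$ descend. By Proposition 4, we may assume that it is adapted to $K$.

If $N'=N+1$, choose a far-away radial ray outside the sector, and a small disc $\Delta_{N+1}$ centred at its finite end. In $\mathbb C$, let them avoid the arcs, $K$, $f(\partial K)$ and $P$. This ray is arm $N+1$, and $T_{N+1}$ is its union with $\Delta_{N+1}$.

Choose $R'$ so large that $\{|z|<R'/2\}$ contains $K$, $f(\partial K)$, $P\cap\mathbb C$, the traps, and all arcs apart from their rays at $\infty$. Put
$$K'=\{|z|\le R'\},\qquad E'=\widehat{\mathbb C}\setminus K',\qquad \Theta=\{|z|\ge2R'\}\cup\{\infty\}.$$

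For $1\le i\le N$, let $T_i$ be the union of $U_i^n$ and arm $i$. Add the bridge and $\ell$ to $T_1$. Take $n$ so large that $U_i^n$ contains $t_i$ and $\Sigma\cap U_i$. If there is no bridge, require also $x\in U_1^n$. If there is one, require that $U_1^n$ contain $f(\ell)$, and a neighbourhood of $f(t')$ when $f(t')\ne t_1$. Each $T_i$ is connected, and $x\in T_1$.

### 4.2. Flanks

Let $\gamma$ be the bridge or one of the first $N$ arms. Near each $s\in(0,1)$ with $\gamma(s)\in K$ we have $f(\gamma(s))=\gamma(\tau(s))$, where $\tau(s)<s$. Choose $s_1$ close to $1$, with $\gamma(s_1)\in\operatorname{int}\Theta$ for an arm. Then choose $s_0>0$ small, and below all the values $\tau(s)$ with $s\le s_1$ and $\gamma(s)\in K$.

There is a band $\beta(s,r)$ along $\gamma([s_0,s_1])$ such that
$$f(\beta(s,r))=\beta(\tau(s),\pm r)\qquad\text{for } s \text{ near }\gamma^{-1}(K).$$
Indeed, $s-\tau(s)$ is bounded below, so we can build $\beta$ in finitely many steps of increasing $s$. Where the equation is imposed, it defines $\beta$ from the part already built, through a local inverse of $f$. The sign is chosen to keep $r>0$ on the left. Across the gaps we interpolate, narrowing the band as necessary. We take the band straight near $s_0$, and along the final ray of an arm.

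The two long sides of a thin such band are the *flanks* of $\gamma$. Cut a short final piece off the drain assigned to each side of $\gamma$. Join this drain to the beginning of the flank on that side, through the small sector in $E$ between the drain and $\gamma$.

Let $T_0$ be the union of all drains, prolonged in this way. It consists of arcs that are disjoint except at $\infty$, and it meets the other $T_i$ only at $\infty$. Put $T=\bigcup_{i\ge0}T_i$.

Each component of $\operatorname{int}K'\setminus(K\cup\bigcup_{i\ge1}T_i)$ borders a subarc of the bridge or of one of the first $N$ arms. If $s_0$ and $1-s_1$ are small and the bands are thin, each of these finitely many components meets a flank. Consequently:

**(H)** *Every component of $\operatorname{int}K'\setminus(K\cup T)$ borders a subarc of $T_0\setminus K$.*

We define a continuous *height* on each $T_i$. For $1\le i\le N$, it is $0$ on $U_i^n$, the arc parameter on the arm and bridge, and $1$ on $\ell$. On $T_0$ it increases strictly along each prolonged drain, and equals $1+s$ on the flanks.

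If $z\in T_i$ is close enough to $K$, then $f(z)\in T_i$. Moreover, $f(z)$ has smaller height than $z$ or, for $i\ge1$, lies in $U_i^n$.

### 4.3. The model map

We define a continuous map $F$, finite outside $K$, on
$$X_0=K\cup\partial K'\cup f(\partial K)\cup(P\cap\mathbb C)\cup\bigl(T\cap\{|z|\le2R'\}\bigr).$$
Set $F=f$ near $K$. On $T_{N+1}$, let $F$ be the centre of $\Delta_{N+1}$.

What remains of $T_i$, for $0\le i\le N$, is a finite union of intervals. On each interval, $F$ starts from the value prescribed at its first end and quickly runs down $T_i$. It runs to the centre of $\Delta_i$ if $i\ge1$, and to $\Theta$ if $i=0$. It stays at that centre, or within $\Theta$, until just before the other end. There it climbs $T_i$ to the prescribed value. At an end with no prescribed value, the descent or climb is omitted.

If the climbs are late enough, $F$ lowers height during every descent and climb. By compactness we obtain the following.

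**(F1)** For $i\ge1$, $F$ maps $T_i\cap X_0$ into $T_i\cap\{|z|<R'/2\}$, and some iterate maps it into $\Delta_i$. Where $|z|\ge R'/2$, its value is the centre of $\Delta_i$.

**(F2)** $F$ maps $T_0\cap X_0$ into $T_0\cup\Theta$, and all these orbits reach $\Theta$ in bounded time. Where $|z|\ge R'$, its values lie in $\Theta$.

The rest of $X_0$ is a finite graph. We include $P\cap\mathbb C$ among its vertices and call its edges *free*. At vertices outside $T$ put $F=3R'$, except that the isolated vertex $y'$ is sent to the centre of $\Delta_1$. By (S2), an endpoint of a free edge on $\partial K$ lies in some $T_i$ with $i\ge1$, and $f$ maps a neighbourhood of it into $\Delta_i$.

Split each free edge at a midpoint, and put $F=3R'$ there. Define $F$ on each half-edge as follows.

- If the value at its vertex lies in $\Theta$, then $F$ stays in $\Theta$.
- Otherwise the vertex lies in some $T_i$. Then $F$ runs inside $T_i$ to $\Theta$, and stays in $\Theta$. For $i\ge1$, it meets $\partial K'$ exactly once, with nonzero speed.

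Thus every passage between two basins goes through a point that leaves $K'$.

Call the bounded components of $\mathbb C\setminus X_0$ *holes*. They lie in $K'$. For a hole $\mathcal H$, put $m_{\mathcal H}=3R'+\max_{\partial\mathcal H}|F|$. To each edge of $\partial\mathcal H$ that is free or lies in $T_0\setminus K$, attach at its midpoint a short *spur* pointing into $\mathcal H$. Along the spur, let $F$ run in $T_0\cup\Theta$ to the value $m_{\mathcal H}+1$. Let $X$ be the union of $X_0$ and the spurs.

After subdivision, all open edges are real analytic. A small reparametrisation makes $F$ smooth on the edges and constant near the vertices outside $K$, and preserves the properties above.

Now $F$ extends to a neighbourhood of $X$ so that it equals $f$ near $K$, is smooth elsewhere, and satisfies $\bar\partial F=0$ on $X$. To see this, use $F(s+it)=F(s)+itF'(s)$ in a holomorphic chart that straightens an edge. Then patch with a partition of unity.

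Let $\Xi$ be the union of $X\setminus\operatorname{int}K$, $T\cap X$, and the orbits in $K$ of $y$ and of the critical values of $f|_K$. This set is compact, and $F(\Xi)\subset\Xi\cup\Theta$. Every orbit in $\Xi$ reaches $\Theta\cup\bigcup F(\Delta_i)$ in bounded time.

### 4.4. Approximation

Choose open discs $\Delta_i^-\Subset\operatorname{int}\Delta_i$, concentric with $\Delta_i$ and containing $F(\Delta_i)$. Put
$$O=\{|z|>3R'/2\}\cup\{\infty\}\cup\bigcup\Delta_i^-.$$
Let $C\ge1$ be a local Lipschitz constant for $F$ near the compact set $\Xi\setminus F^{-1}(O)$. There is a positive piecewise linear function $r$ on $\mathbb C$, constant near $\infty$, such that
$$r(F(z))\ge25C\,r(z)\qquad\text{for } z\in\Xi\setminus F^{-1}(O). \tag{4.1}$$

To construct it, take a continuous $\theta:\widehat{\mathbb C}\to[0,1]$ that equals $1$ off $O$ and $0$ on $\Theta\cup\bigcup F(\Delta_i)$. Put $\nu(z)=\sum_{k\ge1}\prod_{j=1}^k\theta(F^j(z))$, where a product is zero as soon as one factor is. This is a finite sum, continuous on $\Xi$, and $\nu=1+\nu\circ F$ off $F^{-1}(O)$. Let $r$ closely approximate $(26C)^{-\nu}$ on $\Xi$.

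Put $\psi=\operatorname{dist}(\cdot,X)/r$ and $Y_\delta=\{\psi\le\delta\}$. All error terms below are uniform as $\delta\to0$.

**Lemma 6.** *For each small $\delta>0$ there is a rational map $g$ such that:*

*(a) $g-F=o(\delta)$ on $Y_\delta$;*

*(b) the poles of $g$ in $K'$ are those of $f$ in $K$, together with exactly one point in each hole;*

*(c) $g$ has no critical point on $\partial K'$, and each critical point $c\in K'$ satisfies either $|g(c)|>2R'$, or $c\in Y_{2\delta}$ and $g(c)-F(c)=o(\delta)$.*

*Proof.* The semialgebraic function $\psi$ has finitely many local maximum values. Hence there is $t_0>0$ such that every component of $\{\psi>t\}$, for $0<t<t_0$, meets $\{\psi\ge t_0\}$. It follows that, for small $t$, each component of $\widehat{\mathbb C}\setminus X$ contains exactly one component of $\widehat{\mathbb C}\setminus Y_t$. Fix a point $q$ in each component of $\widehat{\mathbb C}\setminus X$, taking $q=\infty$ in the unbounded one.

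On $Y_{3\delta}$ we have $\bar\partial F=O(\delta)$, and $\bar\partial F$ vanishes on $X$. So the Cauchy transform of $\mathbf 1_{Y_{3\delta}}\bar\partial F$ is
$$O\bigl(\delta\cdot\operatorname{area}(Y_{3\delta}\setminus X)^{1/2}\bigr)=o(\delta).$$
Subtracting it from $F$ gives a function meromorphic near $Y_{2\delta}$. By Runge's theorem, there is a rational $h$ with $h-F=o(\delta)$ on $Y_{2\delta}$, whose poles outside $K$ are among the points $q$.

Hilbert's lemniscate theorem [Ra, §5.5] states that, for a full compact set and a neighbourhood of it, some polynomial has modulus $<1$ on the set and $>1$ outside the neighbourhood. For each $q$, apply it in a coordinate that sends $q$ to $\infty$. This gives a rational $u_q$ whose only pole is $q$. It satisfies $|u_q|<1$ outside the component of $\widehat{\mathbb C}\setminus Y_\delta$ containing $q$, and $|u_q|>1$ on the part of that component where $\psi\ge2\delta$.

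For large $m$, the function $u=\sum_q u_q^m$ has $|u|<1$ on $Y_\delta$ and $|u|>1$ on $\{\psi\ge2\delta\}$. After multiplying by a constant near $1$, it has no critical value of modulus $1$.

For large $j$, the map $g_j=h+u^j$ satisfies (a) and (b). Suppose that critical points $c_j\in K'$ of $g_j$ converge to $c$ along a subsequence.

- If $|u(c)|>1$, then $|h|$ is bounded near $c$ by a fixed power of $|u|$. So $g_j(c_j)\to\infty$.
- If $|u(c)|\le1$, then $\psi(c)<2\delta$ and $u(c_j)^j\to0$. The limit is clear when $|u(c)|<1$. When $|u(c)|=1$, it follows from the critical point equation $u^j=-h'u/(ju')$.

This proves the alternative in (c) for large $j$. Finally, add a tiny generic multiple of $z$ to remove any critical points from $\partial K'$. ∎

### 4.5. Verification

Take $g$ from Lemma 6 with $\delta$ small. Then $g(\Delta_i)\subset\operatorname{int}\Delta_i$. Let $M'$ and $U_i'$ be the sets of §2 for $(g,K')$.

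For $z\in\Xi$, let $D_z\subset Y_\delta$ be the closed disc with centre $z$ and radius $\delta r(z)/2$. Write $tD_z$ for the concentric disc scaled by $t$. By (4.1):

**(∗)** *Suppose $z\in\Xi$, $|\zeta-z|\le3\delta r(z)$ and $g(\zeta)-F(\zeta)=o(\delta)$. If $F(z)\notin O$, then $g(\zeta)\in\frac14D_{F(z)}$. If $F(z)\in O$, then $g(\zeta)$ lies in $E'$ or in $\operatorname{int}\Delta_i$, according to the part of $O$ that contains $F(z)$.*

Iterating (∗) gives
$$D_z\cap K'\subset U_i'\qquad\text{for } z\in T_i\cap X,\ i\ge1, \tag{4.2}$$
$$D_z\subset M'\qquad\text{if the } F\text{-orbit of } z\in\Xi\text{ reaches }\Theta. \tag{4.3}$$
For (4.2), note that a nonempty $D_z\cap K'$ is convex and meets the connected set $T_i\cap K'$.

Conclusion 1 of Proposition 5 follows from Lemma 6. Conclusions 2 and 3 follow from (∗), applied to a path in $T_1$ and to the orbit of $y$. It remains to show that we have a stage.

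**Condition (S4).** Use a path in $T_i$ that ends where arm $i$ meets $\partial K'$. Then apply (4.2) and (F1).

**Condition (S2).** We have $F(\partial K')\subset\Theta\cup\bigcup_{i\ge1}T_i$. Hence $g(\partial K')\subset E'\cup\bigcup U_i'$. If $z$ and $g(z)$ both lie on $\partial K'$, then $F(z)$ lies on an arm close to $\partial K'$. So $g^2(z)$ lies in the interior of a trap, by (F1) and (∗).

**Condition (S3).** Let $c\in K'$ be a critical point whose image $\zeta=g(c)$ lies neither in $E'$ nor in a trap.

Suppose first that $c\in K$. Cauchy's estimate gives $g'-f'=o(1)$ on $K$. So $c$ is close to a zero $c_0$ of $f'$, which lies in $\operatorname{int}K$ by (S2). Near $c_0$ we have $g'-f'=o(\delta)$, and therefore
$$|f(c)-f(c_0)|\le|f'(c)|=o(\delta).$$
Thus $\zeta\in D_{f(c_0)}$, and (4.2) or (4.3) applies.

Now suppose that $c\notin K$. Apply (∗) with $z$ a point of $X$ nearest to $c$. This gives $\zeta\in\frac14D_v$, where $v=F(z)\in T\cup f(\partial K)$. Again (4.2) or (4.3) applies, unless $v$ lies on a free half-edge $e\subset f(\partial K)$ that issues from some $T_i$ with $i\ge1$.

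In that remaining case, $g$ maps every $D_w$ with $w\in e$ into $E'\cup U_i'$. If $g(\zeta)\in E'$, then $\zeta\in M'$. So assume $|g(\zeta)|\le R'$. We join $\zeta$ to $T_i$ by a path in these discs on which $|g|\le R'$.

Fix, independently of $\delta$, a short subarc $e_*$ around the unique point of $e$ where $|F|=R'$. Choose it so that $|F|$ has positive derivative along $e_*$, and $r$ varies on it by a factor less than $2$. The point $v$ cannot lie beyond $e_*$.

If $v\in e_*$, move $\zeta$ along $\zeta+w-v$ as $w$ runs from $v$ back to the beginning of $e_*$. This point stays in $\frac12D_w$, where $g'=\partial F(w)+o(1)$ by Cauchy's estimate. So $|g|$ decreases along the way.

On the part of $e$ before $e_*$, $|F|$ is bounded by a constant less than $R'$. There we move straight to $e$ and follow it back to $T_i$. The whole path lies in $K'$ and maps into $U_i'$, so $\zeta\in U_i'$.

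**Condition (S1).** Let $M_0$ be the component of $M'$ containing $E'$. By (4.3), it contains $T_0$, and hence the poles in $K$.

Every spur lies in $M'$. The tip of a spur in a hole $\mathcal H$ lies in a component of $\{|g|>m_{\mathcal H}\}$ that misses $\partial\mathcal H$. By the maximum principle, this component contains the unique pole in $\mathcal H$. Thus each spur in $\mathcal H$ is joined to that pole within $M'$.

Within one component of $\operatorname{int}K'\setminus(K\cup T)$, the holes are linked across free edges, which carry spurs on both sides. By (H), one of these holes has a spur attached to $T_0$. Hence all poles of $g$ in $K'$ lie in $M_0$.

Let $z\in K'$ with $g(z)\in M_0$. Take a path in $M_0$ from $g(z)$ to $\infty$. Lift it from $z$ until it reaches a pole or $\partial K'$. The lift lies in $M'$. Its endpoint lies in $M_0$, since $M'$ is open and so $M'\cap\partial K'\subset M_0$. Hence $z\in M_0$. Induction on the exit time gives $M'=M_0$.

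Finally, let $i\le N$ and $j\ne i$. Cut the two prolonged drains beside arm $i$ at $|z|=2R'$, at both of their ends. Close them up with two arcs of that circle: one inside the drain sector, and one short arc across arm $i$. This gives a Jordan curve in $M'$.

Consider the path that runs from $\Delta_i$ through $U_i^n$ and arm $i$ to $\infty$, and returns along arm $j$ and through $T_j$ to $\Delta_j$. It crosses the curve exactly once. So $M'$ separates $\Delta_i$ from $\Delta_j$.

This completes the proof of Proposition 5. ∎

## 5. Proof of the theorem

The data $f_0(z)=z/3$, $K_0=\{|z|\le1\}$ and $\Delta_1=\{|z|\le\frac12\}$ form a stage. Let $(x_n,G_n)$ list, each infinitely often, all pairs consisting of a point of $\mathbb Q+i\mathbb Q$ and an open disc with rational centre and radius.

Obtain $(f_{n+1},K_{n+1})$ from $(f_n,K_n)$ by Proposition 5 with $G=G_n$. Take $x=x_n$ if $x_n\in K_n$ and $f_n(x_n)$ lies in the interior of a trap. Otherwise take $x=0$. Add one trap at each step until there are $N$ of them, or at every step if $N=\infty$.

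The inclusions $f_{n+1}(\Delta_i)\subset\operatorname{int}\Delta_i$ persist under small perturbations on $K_{n+1}$. So do conclusions 2 and 3, since by compactness they involve only finitely many iterates. Choose the errors $\varepsilon_n$ summable, and decreasing so fast that all these properties pass to $f=\lim f_n$.

The function $f$ is meromorphic on $\mathbb C$. It has infinitely many poles, so it is transcendental. Each trap $\Delta_i$ lies in the immediate basin $A_i$ of an attracting fixed point in $\Delta_i$.

Suppose $x\in\mathbb Q+i\mathbb Q$ and $f(x)\in\operatorname{int}\Delta_i$. Then $x$ was treated at some late step, so $x\in A_i$. Every component of $f^{-1}(\operatorname{int}\Delta_i)$ contains such a point. Hence
$$f^{-1}(\operatorname{int}\Delta_i)\subset A_i .$$

If $f$ maps a Fatou component $V$ into a Fatou component $A$, then $A\setminus f(V)$ has at most two points [Bo, Theorem 1]. So every Fatou component that maps into $A_i$ meets $f^{-1}(\operatorname{int}\Delta_i)$, and therefore equals $A_i$. Thus $f^{-1}(A_i)=A_i$, and $A_i$ is the full basin.

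By conclusion 3, the set $\bigcup A_i$ is dense in $\mathbb C$. Hence there are no other Fatou components. ∎
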